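\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\EDdeg}{EDdeg}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}

\title[Nearest point problems with only real critical points]{Taut manifolds and nearest point problems with only real critical points}
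\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Euclidean distance degree, taut submanifold, Dupin submanifold, non-isolated critical point, hyperbolic polynomial, characteristic cycle}
\subjclass[2020]{14P05, 53C40, 32S60, 90C26}

\begin{document}

\begin{abstract}
Let $M$ be a compact connected smooth submanifold of $\R^N$. We show that $M$ is algebraic, with all complex critical points of a general distance function lying on $M$, if and only if $M$ satisfies the local differential condition of Dupin. In this case the Euclidean distance degree of $M$ is the sum of its mod $2$ Betti numbers. As consequences, every compact Dupin submanifold is taut, with no hypothesis on the multiplicities of its principal curvatures, and the dual variety of every taut submanifold of a sphere is defined by a hyperbolic polynomial. We also determine the limit of the complex critical points as the data approach an arbitrary real point. The proof combines an induction on non-isolated critical sets with a connectedness theorem for complex wave fronts.
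\end{abstract}

\maketitle

\section{Introduction}

To find the point of an algebraic model nearest to a data point $u$, one computes the critical points of $d_u(x)=|x-u|^2$. The number of complex critical points for general $u$ is the Euclidean distance (ED) degree of the model \cite{DHOST}. Usually only some of these points are real. For an ellipse there are four, and two of them collide and become non-real when $u$ leaves the region bounded by the evolute. For a circle there are two, and they are always real. The only special data point is now the center, where the critical locus is non-isolated.

Maxim, Rodriguez and Wang \cite{MRW} described what happens at special data points of an arbitrary affine variety $X$. They proved that, for a general linear function $g$,
\begin{equation}\label{eq_MRW}
\lim_{t\to0}\Crit\big((d_u-tg)|_{X_\reg}\big)=\sum_i n_i\cdot\Crit(g|_{X_i}),
\end{equation}
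where the $X_i$ are strata and the $n_i$ are multiplicities in a characteristic cycle of vanishing cycles. This recovers the ED degree from a special data point, provided that no critical point escapes to infinity. The $n_i$ are hard to compute in general, and \eqref{eq_MRW} does not say which critical points are real. In this paper we characterize the compact manifolds that behave like the circle, and we solve these problems for all of them.

Let $M\subset\R^N$ be a compact connected $C^\infty$ submanifold, and let $\beta(M)$ be the sum of its Betti numbers with coefficients in $\mathbb Z/2$. The \emph{focal set} of $M$ consists of the $u\in\R^N$ for which $d_u|_M$ is not a Morse function. One says that $M$ is \emph{taut} if every Morse function $d_u|_M$ has exactly $\beta(M)$ critical points. We say that $M$ is \emph{Dupin} if, on the boundary of a thin tube around $M$, every simple principal curvature is constant along its own lines of curvature. When $M$ is a hypersurface, this can be checked on $M$ itself. The usual definitions also impose a condition at multiple principal curvatures, which we do not need.

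We call $M$ \emph{algebraic} if it is a semialgebraic set. Then $M$ is a Nash manifold, and its Zariski closure $X\subset\C^N$ is irreducible of dimension $\dim M$. For general real $u$ the Morse inequalities give
\begin{equation}\label{eq_ineq}
\beta(M)\le|\Crit(d_u|_M)|\le|\Crit(d_u|_{X_\reg})|=\EDdeg(X).
\end{equation}
The main result says that equality on the left for all general $u$ is equivalent to equality on the right for all general $u$, and that both are local conditions.

\begin{theorem}\label{thm_main}
For a compact connected $C^\infty$ submanifold $M\subset\R^N$, the following are equivalent.
\begin{enumerate}
\item $M$ is Dupin.
\item The focal set of $M$ contains no smooth hypersurface.
\item For every $u\in\R^N$, the function $d_u|_M$ is Morse--Bott.
\item $M$ is taut.
\item $M$ is algebraic and $\EDdeg(X)=\beta(M)$.
\item $M$ is algebraic and, for general $u\in\R^N$, all complex critical points of $d_u|_{X_\reg}$ lie on $M$.
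\end{enumerate}
\end{theorem}

No assumption is made on the complex singularities of $X$, or on its position with respect to the isotropic quadric at infinity.

The theorem is deduced from its spherical form. Write $\ell_w(y)=w\cdot y$ for the height functions on the unit sphere $S^N\subset\R^{N+1}$.

\begin{theorem}\label{thm_hyp}
Let $M\subset S^N$ be a compact connected Dupin submanifold. There is an irreducible homogeneous polynomial $P(w,t)$ of degree $\beta(M)$, monic in $t$, such that for every real $w$ the roots of $P(w,\cdot)$ are the critical values of $\ell_w|_M$. Thus $P$ is hyperbolic, and it defines the dual variety of the Zariski closure of $M$.
\end{theorem}

For the manifolds of Theorem \ref{thm_main}, formula \eqref{eq_MRW} becomes explicit and needs no hypothesis at infinity.

\begin{corollary}\label{cor_limit}
Let $M$ satisfy the conditions of Theorem \ref{thm_main}. Let $u\in\R^N$ be arbitrary, and let $C_1,\dots,C_r$ be the connected components of $\Crit(d_u|_M)$. For a general real linear function $g$, no point of $\Crit((d_u-tg)|_{X_\reg})$ goes to infinity as $t\to0$, and
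\[
\lim_{t\to0}\Crit\big((d_u-tg)|_{X_\reg}\big)=\sum_{j=1}^r\Crit(g|_{C_j}),\qquad \EDdeg(X)=\sum_{j=1}^r\beta(C_j).
\]
\end{corollary}

Some implications in Theorem \ref{thm_main} are known. Pinkall \cite{Pi} proved $(4)\Rightarrow(1)$, Ozawa \cite{Oz} proved $(4)\Rightarrow(3)$, and Wiesendorf \cite{Wi} proved $(3)\Rightarrow(4)$. Thorbergsson \cite{Th} and Pinkall \cite{Pi} proved $(1)\Rightarrow(4)$ when the principal curvatures have constant multiplicities. Whether this hypothesis can be dropped is a long-standing question; see \cite{Ce}. Kuiper \cite{Ku} asked whether taut submanifolds are algebraic. This was shown in dimension at most four by Cecil, Chi and Jensen \cite{CCJ}, and in general by Chi \cite{Chi}. We do not use these two papers, and we obtain algebraicity from the Dupin condition alone.

The central new implications are $(1)\Rightarrow(5)$ and $(1)\Rightarrow(6)$. As far as we know, these conclusions were available only in examples where a normal form, such as the singular value decomposition, exhibits all complex critical points \cite{BD,BiD,DLOT}. Taut submanifolds have not been classified, and they need not be homogeneous. The implication $(6)\Rightarrow(1)$ is elementary, and is related to the fact that real fibered morphisms are unramified at smooth real points \cite{KS}.

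The idea of the proof is as follows. The Dupin condition prevents real critical points from meeting non-real ones over real data. To conclude that there are no non-real ones, we show that a certain part of the complexified wave front of $M$ is connected. This uses Morse theory for a perverse sheaf. We then show that the real normal lines form an open and closed subset of that part. Near a non-isolated critical set this requires the same result for a manifold of smaller dimension, in a form that allows perturbations.

Section \ref{sec2} contains the preliminaries, including algebraicity. Section \ref{sec3} proves the connectedness theorem. Theorems \ref{thm_main} and \ref{thm_hyp} are proved in Section \ref{sec4}, and Section \ref{sec5} gives applications.

\section{Preliminaries}\label{sec2}

For semialgebraic geometry we refer to \cite{BCR}. Recall that a $C^\infty$ semialgebraic function or submanifold is real analytic; such objects are called Nash.

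\subsection{Folds and the Dupin condition}\label{ss_fold}
A critical point of a function is a \emph{fold} if the Hessian has a one-dimensional kernel on which the third derivative is nonzero.

\begin{lemma}\label{lem_persist}
Let $F(x,a,\epsilon)$ be smooth. Suppose that $F(\cdot,a_0,0)$ has a fold at $x_0$, and that $\partial_a\partial_xF$ is surjective there. Then for every small $\epsilon$ some function $F(\cdot,a,\epsilon)$ has a fold.
\end{lemma}
\begin{proof}
The equations $\partial_xF=0$ and $\det\partial_x^2F=0$ have independent differentials in $(x,a)$. Apply the implicit function theorem.
\end{proof}

In this situation the nearby parameters $a$ at which the fold persists form a smooth hypersurface. If $F$ is analytic, the fold splits on one side of this hypersurface into two non-real critical points.

On a hypersurface with unit normal $\nu$, the function $d_u$ has a fold at $x$ exactly when $u=x+\nu/\kappa$, for a simple principal curvature $\kappa\neq0$ with nonzero derivative in its own principal direction. In any codimension, the folds of the functions $d_u$ are the Whitney folds of the normal exponential map, and these are the same for $M$ and for a tube around $M$. Hence \emph{$M$ is Dupin if and only if no function $d_u|_M$ has a fold.} For $M\subset S^N\subset\R^{N+1}$ this says that no height function has a fold.

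Having a fold at $x$, and being Morse--Bott at $x$, depend only on the contact of $M$ with the level sphere through $x$. By Lemma \ref{lem_persist}, a fold contact with a hyperplane gives fold contacts with nearby spheres. So the Dupin condition is preserved by stereographic projection. We will use the following known result.

\begin{theorem}[\cite{Oz,Wi}]\label{thm_OW}
A compact submanifold $M\subset\R^N$ is taut if and only if all functions $d_u|_M$ are Morse--Bott. In that case their critical submanifolds are taut.
\end{theorem}

\subsection{Algebraicity}
The first step of the next proof is a uniform version of Pinkall's observation that a Dupin hypersurface with constant multiplicities is locally algebraic; see \cite{CCJ}.

\begin{proposition}\label{prop_alg}
A compact connected Dupin submanifold is algebraic.
\end{proposition}
\begin{proof}
The manifold $M$ is the image of a component of its tube under $x\mapsto x-\epsilon\nu$. So we may assume that $M$ is a hypersurface in $\R^{n+1}$. Let $M^\circ$ be the dense open set where the multiplicities of the principal curvatures are locally constant.

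\emph{Step 1. There is $d=d(n)$ such that the germ of $M$ at any $x_0\in M^\circ$ lies in a hypersurface of degree at most $d$.}
On $M^\circ$ each principal curvature $\kappa$ is constant along the leaves of its eigendistribution; for multiple $\kappa$ this follows from the Codazzi equation. Hence the leaves are open pieces of round spheres or affine subspaces \cite[Chapter 2]{CR}. The geodesic of a leaf through $x$ with unit velocity $e$ lies on the circle
\[
\rho\longmapsto x+\frac{\rho e+\rho^2a/2}{1+\rho^2|a|^2/4},\qquad
a=\kappa\nu+\sum_{\kappa'\neq\kappa}\frac{\operatorname{pr}_{\kappa'}(\operatorname{grad}\kappa)}{\kappa-\kappa'},
\]
where $\operatorname{pr}_{\kappa'}$ is the projection onto the eigenspace of $\kappa'$.

Write $M$ as a graph near $x_0$, and choose a principal basis $e_1,\dots,e_n$ at $x_0$. Extend each $e_i$ to a unit principal vector field by projecting it to the eigenspaces. Let $\phi_i^\rho$ move each point by $\rho$ along the resulting circle. Then $\phi_i^\rho(x)$ is a Nash function of $\rho$, $e_i$ and the $3$-jet of $M$ at $x$, where the jet varies in the Nash manifold of jets with the given multiplicities. Only finitely many such Nash functions occur for a given $n$.

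For small $\rho$ the map $\phi_i^\rho$ is a local diffeomorphism of $M$. By the chain rule, the $k$-jet of $M$ at $\phi_i^\rho(x)$ is a semialgebraic function of $\rho$, $e_i$ and the $(k+3)$-jet at $x$. So $\phi_n^{\rho_n}\circ\dots\circ\phi_1^{\rho_1}(x_0)$ is a semialgebraic function of the $\rho_i$, the $e_i$ and the $3n$-jet at $x_0$. As the $\rho_i$ vary, it fills a neighborhood of $x_0$. The germ therefore lies in a member of one of finitely many semialgebraic families of sets of dimension at most $n$. This gives the bound $d$.

\emph{Step 2.} For $x\in M$, let $I_x$ be the ideal of polynomials whose restriction to $M$ has zero Taylor series at $x$. It is prime. It contains no nonzero polynomial in the $n$ graph coordinates, so its height is at most one. The condition $p\in I_x$ is closed in $(x,p)$. By Step 1 and compactness of the sphere of polynomials of degree at most $d$, we get $I_x=(p_x)$ with $p_x$ irreducible of degree at most $d$. Moreover $\deg p_x$ is lower semicontinuous.

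By Step 1, the class $[p_x]$ modulo scalars is locally constant on a dense open set. Let $A$ be the complement of the largest such set, and suppose $A\neq\emptyset$. Choose $x_0\in A$ such that $j=\deg p_{x_0}$ is maximal on $A$. On a small ball $B$ around $x_0$ we have $\deg p_x=j$ for $x\in A$. Each component of $B\setminus A$ has a boundary point in $A\cap B$, and by irreducibility the polynomial of the component is the polynomial of that point. So $\deg p_x=j$ on all of $B$.

For large $k$, consider the linear map sending a polynomial of degree at most $j$ to the $k$-jet of its restriction to $M$ at $x$. Its kernel is a line at $x_0$, and it contains $p_x$. Hence the kernel is $\R p_x$ near $x_0$, and $x\mapsto[p_x]$ is smooth there. Its derivative vanishes on a dense set, so it is constant near $x_0$. This contradicts $x_0\in A$.

Thus $p_x=p$ for all $x$. The set $M\cap\{dp\neq0\}$ is dense in $M$, and it is a union of connected components of $\{p=0,\ dp\neq0\}$. So $M$ is semialgebraic.
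\end{proof}

\subsection{Eikonal families}\label{ss_eik}
Height functions do not form a class closed under the induction we need. The following class is closed under it.

\begin{definition}
Let $C$ be a compact connected Nash manifold, and let $s=(w,\sigma)$ vary in a ball in $\R^m\times\R^p$. A Nash family of functions $G_s(y)=G(y,s)$ on $C$ is \emph{eikonal} if no $G_s$ has a fold and, for each $s$, the map $y\mapsto\nabla_wG(y,s)$ embeds $C$ in the unit sphere of $\R^m$.
\end{definition}

The basic example is $G(y,w)=\ell_w(y)$ on a Dupin submanifold of a sphere. The first assertion below is modeled on Ozawa's theorem.

\begin{lemma}\label{lem_MB}
Every member of an eikonal family is Morse--Bott. The parameters of the members that are not Morse form a closed semialgebraic set of codimension at least two.
\end{lemma}
\begin{proof}
Near a degenerate critical point of $G_{s_0}$, fix $\sigma$ and split off the nondegenerate variables. This leaves a family $g(x,w)$ with $x\in\R^k$, such that $g(x,w_0)-g(0,w_0)$ has order at least $3$. The map $\gamma(x)=\nabla_wg(x,w_0)$ is an immersion into the unit sphere. Choose coordinates in which $d\gamma_0$ is an isometry. Then
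\begin{equation}\label{eq_gamma}
\gamma(0)\cdot\gamma(x)=1-\tfrac12|x|^2+O(|x|^3),\qquad d\gamma_0(a)\cdot\gamma(x)=a\cdot x+O(|x|^2).
\end{equation}

Suppose that $g(\cdot,w_0)$ is not constant, and let $g_d$, with $d\geq3$, be its first nonconstant homogeneous term. Put $w=w_0+\epsilon^{d-1}d\gamma_0(a)+\epsilon^{d-2}c\,\gamma(0)$. Then $\epsilon^{-d}(g(\epsilon\xi,w)-g(0,w))$ is analytic in $\epsilon$. At $\epsilon=0$ it equals
\[
g_d(\xi)-\tfrac c2|\xi|^2+(a+c^2a')\cdot\xi
\]
for a constant vector $a'$, which is zero if $d>3$.

Let the unit vector $\xi_0$ maximize $|g_d|$, and say $g_d(\xi_0)=q>0$; the other sign is symmetric. The Hessian of $g_d$ at $\xi_0$ has eigenvalue $d(d-1)q$ on $\xi_0$, and its other eigenvalues are at most $dq$. The third derivative along $\xi_0$ is $d(d-1)(d-2)q\neq0$. So for $c=d(d-1)q$ and suitable $a$, the displayed function has a fold at $\xi_0$. This contradicts Lemma \ref{lem_persist}. Hence $g(\cdot,w_0)$ is constant, and $G_{s_0}$ is Morse--Bott.

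The pairs $(y,s)$ with $y\in\Crit(G_s)$ form a manifold whose dimension is that of the parameter space. By \eqref{eq_gamma}, moving $w$ in the direction $\gamma(0)$ produces a nearby nondegenerate critical point. So the degenerate pairs have codimension at least one. Their projection to the parameters has fibers of positive dimension, which gives the second assertion.
\end{proof}

In particular, the Morse parameters in any ball form a connected set, and all Morse members have the same number $b$ of critical points. For Morse parameters we set
\[
P_G(s,t)=\prod_{y\in\Crit(G_s)}\big(t-G_s(y)\big).
\]
We say that $P_G$ is \emph{analytic at $s_0$} if its coefficients extend analytically to a neighborhood of $s_0$. Two operations preserve eikonal families.

\emph{Reduction.} Let $C_1$ be a component of $\Crit(G_{s_0})$. Fiber a Nash tubular neighborhood over $C_1$. For $s$ near $s_0$, the function $G_s$ has a unique nearby critical point $\chi(y,s)$ on the fiber over $y$. Put $G^1(y,s)=G(\chi(y,s),s)$. The critical points of $G^1_s$ correspond to those of $G_s$ near $C_1$, with the same values and the same folds. Also $\nabla_wG^1=(\nabla_wG)\circ\chi$. So $G^1$ is an eikonal family on $C_1$. Near $s_0$, the polynomial $P_G$ is the product of the polynomials $P_{G^1}$ over all components $C_1$.

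\emph{Rescaling.} If $G_0=0$, put $\widetilde G(y,s,\tau)=\tau^{-1}G(y,\tau s)$. This is Nash near every point with $\tau=0$, and $\nabla_w\widetilde G(y,s,\tau)=\nabla_wG(y,\tau s)$. It has no folds for $\tau\neq0$, hence none for $\tau=0$ by Lemma \ref{lem_persist}. So $\widetilde G$ is eikonal, with $\tau$ as an additional parameter.

\subsection{Morse theory for perverse sheaves}\label{ss_morse}
Let $\pi:E\to\bP(V)$ be a finite morphism from a normal irreducible projective variety of dimension $d$. The complex $\mathcal P=\pi_*IC_E$ is perverse, and $\mathbb H^{-d}(A;\mathcal P)=H^0(\pi^{-1}A;\C)$ for closed $A\subset\bP(V)$. Fix a Whitney stratification of $\pi(E)$ adapted to $\mathcal P$.

For a general Hermitian form $h'$ on $V$, the function $\psi(z)=h'(z)/|z|^2$ is a stratified Morse function. Indeed, these are the height functions of a real algebraic embedding of $\bP(V)$ \cite[Part I, \S2.2]{GM}. Consider a critical point of index $i$ on a stratum $Z$. Its contribution to the relative hypercohomology of sublevel sets is concentrated in degree $i-\dim_\C Z$. Its rank is the multiplicity of the conormal variety of $Z$ in the characteristic cycle of $\mathcal P$; see \cite[Part II, \S6.A]{GM} and \cite[Chapter 5]{Sch}. The long exact sequences of pairs give the following.

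\begin{lemma}\label{lem_morse}
Let $c$ be a regular value of $\psi$. Suppose that every critical point above the level $c$, on a stratum $Z$ of nonzero multiplicity, has index $i$ with $i+d-\dim_\C Z\geq j$. If $j=1$, then $\pi^{-1}\{\psi\le c\}$ is nonempty. If $j=2$, it is also connected.
\end{lemma}

\section{A connectedness theorem for wave fronts}\label{sec3}

We work in the complexification of Lie's space of oriented spheres. Let $n\geq2$ and $V=\C^{n+1}\oplus\C^2$, with
\[
\langle z,z'\rangle=z_+\cdot z_+'-z_-\cdot z_-',\qquad h(z)=\langle z,\bar z\rangle=|z_+|^2-|z_-|^2 .
\]
Let $\Lambda$ be a smooth irreducible projective variety of dimension $n-1$, with a morphism to the Grassmannian of totally isotropic planes $L\subset V$. We assume that this morphism is \emph{Legendrian}: $\langle z,dz'\rangle=0$ for all local sections $z,z'$ of the tautological bundle.

Let $\bP_\Lambda\to\Lambda$ be the bundle of lines $\bP(L)$, and let $\ev:\bP_\Lambda\to\bP(V)$ be the evaluation map. The Legendrian condition says that the image of $d(\ev)$ is tangent to $\bP(L^\perp)$. We assume that $\ev$ is generically finite, and that at least one of the planes $L$ is defined over $\R$. Note that $h$ vanishes on such a plane. Let
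\[
\bP_\Lambda\longrightarrow\widehat E\overset{\pi}{\longrightarrow}\bP(V)
\]
be the Stein factorization. Then $\widehat E$ is normal of dimension $n$.

\begin{theorem}\label{thm_conn}
The subset $\pi^{-1}\{h\le0\}$ of $\widehat E$ is connected, and it meets every prime divisor of $\widehat E$.
\end{theorem}

The proof follows the pattern of the Morse theoretic proofs of Lefschetz theorems in \cite{GM}. The required convexity comes from the Legendrian condition. For a submanifold $Z\subset\bP(V)$, write $\widehat T_zZ\subset V$ for the cone over its embedded tangent space.

\begin{lemma}\label{lem_index}
Let $\psi=h'/|z|^2$ satisfy $|\psi-h/|z|^2|<\epsilon$. Let $z$ be a critical point of $\psi$ on a complex submanifold $Z$, with value $c>\epsilon$. Suppose that $z\in L\subset\widehat T_zZ\subset L^\perp$ for a totally isotropic plane $L$.
\begin{enumerate}
\item If $\dim Z=n-1$, the index of $z$ is at least $1$.
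\item If $\dim Z=n$ and $Z$ contains the germ of $\bP(L)$ at $z$, the index is at least $2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $h_c=h'-c|\cdot|^2$. Up to a positive factor, the Levi form of $\psi|_Z$ at $z$ is the form induced by $h_c$ on $\widehat T_zZ/\C z$. The index is at least the number of its negative eigenvalues. The point $z$ is also critical on $\bP(L)$, so there are two cases.

In the first case, $z$ is a nondegenerate maximum of $\psi$ on $\bP(L)$. Then the Levi form is negative along $L$, which gives (1). In the situation of (2), the real Hessian is negative definite on the tangent plane of $\bP(L)$, which gives (2).

In the second case, $\psi\geq c$ on $\bP(L)$. Then $h$ is positive definite on $L$, and hence on $\bar L$. The space $L^\perp$ is the $h$-orthogonal complement of $\bar L$, so $h$ has signature $(n-1,2)$ on it. On a plane where $h$ is negative definite we have $\psi<\epsilon<c$, so $h_c$ is negative definite there too. Finally, $\widehat T_zZ$ has codimension $n-\dim Z$ in $L^\perp$. This proves both assertions.
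\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_conn}]
Fix $\epsilon>0$, a general $\psi$ as in Lemma \ref{lem_index}, and a regular value $c\in(\epsilon,2\epsilon)$. We check the hypothesis of Lemma \ref{lem_morse} for $\widehat E$ with $j=2$. There is nothing to check on strata of codimension at least two.

At a general point of an open stratum $Z$, we have $\widehat T_zZ=L^\perp$ for a line $\bP(L)\subset\pi(\widehat E)$ through $z$. By taking limits, this holds at every point of $Z$. So Lemma \ref{lem_index}(2) applies.

Let $Z$ be a stratum of codimension one. Over a general point $z\in Z$, the normal variety $\widehat E$ is smooth and $\bP_\Lambda\to\widehat E$ is an isomorphism. If $\ev$ is an immersion at all points over $z$, then near $z$ the complex $\pi_*IC_{\widehat E}$ is a sum of shifted constant sheaves on smooth $n$-dimensional germs. In that case $Z$ has multiplicity zero. Otherwise $d(\ev)$ has rank $n-1$ at some point over $z$, and its image is $T_zZ$. Hence $z\in L\subset\widehat T_zZ\subset L^\perp$ for some $L$ in the family. By taking limits, this holds at every point of $Z$. So Lemma \ref{lem_index}(1) applies.

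Therefore $\pi^{-1}\{\psi\le c\}$ is connected. This compact set contains $\pi^{-1}\{h\le(c-\epsilon)|z|^2\}$ and is contained in $\pi^{-1}\{h<3\epsilon|z|^2\}$. Letting $\epsilon$ tend to zero fast enough, we write $\pi^{-1}\{h\le0\}$ as a decreasing intersection of compact connected sets. So it is connected.

Let $D$ be a prime divisor of $\widehat E$. If its strict transform dominates $\Lambda$, then $D$ meets the image of every line, including the real one, on which $h=0$. Otherwise $D$ is a union of lines of the family. Then $z\in L\subset\widehat T_zZ\subset L^\perp$ on the open strata $Z$ of $\pi(D)$. Apply Lemma \ref{lem_index}(1) and Lemma \ref{lem_morse}, with $j=1$, to the normalization of $D$. We find that $D$ meets $\pi^{-1}\{h<3\epsilon|z|^2\}$ for every $\epsilon$, and hence meets $\pi^{-1}\{h\le0\}$.
\end{proof}

\section{The polynomial of critical values}\label{sec4}

\subsection{Traces}
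In this subsection, $C\subset S^n$ is a compact connected Nash submanifold with $0<\dim C<n$, on which no height function $\ell_v$ has a fold. Let $P(v,t)$ be the polynomial $P_G$ of the family $\ell_v|_C$, and let $b$ be its degree in $t$. \emph{We assume that $P$ is analytic at every real $v\neq0$.}

Let $\cN$ be the set of pairs $(y,v)$, with $y$ in a small complexification of $C$ and $v\in\C^{n+1}\setminus0$, such that $y$ is a nondegenerate critical point of $\ell_v$. It is a connected complex manifold, and $(y,v)\mapsto v$ is a local biholomorphism. The function $t=\ell_v(y)$ on $\cN$ has gradient $y$ with respect to $v$. So the $b$ roots of $P(v,\cdot)$ are distinct for general $v$.

\begin{proposition}\label{prop_trace}
Let $\varphi$ be a holomorphic function on $\cN$, homogeneous of degree $e$ in $v$. Assume the following.
\begin{enumerate}
\item[(a)] For $y$ near some point of $C$, it is a rational function of $v$ whose coefficients are Nash functions of $y$.
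\item[(b)] Near every real zero $(v,t)$ of $P$ with $v\neq0$, it is induced by a meromorphic function on $\{P=0\}$.
\item[(c)] The trace $T(v)=\sum_{y\in\Crit(\ell_v|_C)}\varphi(y,v)$ extends analytically to $\R^{n+1}\setminus0$.
\end{enumerate}
Then $T$ is a polynomial.
\end{proposition}

We first set up the proof. Let $H\subset\bP^{n+1}$ be the Zariski closure of the set of points $[v:\ell_v(y)]$. It is an irreducible hypersurface. Let $E$ be its normalization in the field $\C(H)(\varphi/t^e)$. The natural map $\iota:\cN/\C^*\to E$ is a local biholomorphism.

The function $P$ extends holomorphically over a thin tubular neighborhood $\cU$ of $\R\bP^n$ in $\bP^n$. Let $\cH$ be the normalization of its zero set. By (b), we may identify $\cH$ with an open and closed subset of the part of $E$ over $\cU$. Let $K_\R\subset\cH$ be the compact set of points over $\R\bP^n$.

For $y\in C$ and a real unit normal $\nu$ of $C$ in $S^n$, we call $\{[\alpha y+\gamma\nu:\alpha]\}\subset H$ a \emph{normal line}. Shape operators have real eigenvalues, so $(y,\alpha y+\gamma\nu)\in\cN$ whenever $[\alpha:\gamma]$ is not real. Let $K\subset E$ be the union of $K_\R$ and the images under $\iota$ of all these non-real points. The part of a lifted normal line over $\cU$ is connected, so it lies in $\cH$. Hence $K$ is compact.

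For $\zeta=(v,t)$ put $\langle\zeta,\zeta\rangle=v\cdot v-t^2$. The quadric of isotropic vectors $(v,t,t')\in V$ is a double cover of $\bP^{n+1}$, and $h$ descends to
\[
h(\zeta)=\langle\zeta,\bar\zeta\rangle-|\langle\zeta,\zeta\rangle| .
\]
We have
\begin{equation}\label{eq_h}
h(\zeta)\le2\langle\im\zeta,\im\zeta\rangle,\quad\text{with equality if }\langle\zeta,\zeta\rangle\text{ is real and nonnegative}.
\end{equation}
Let $E^-$ be the preimage of $\{h\le0\}$ in $E$. Since $h=0$ on normal lines, $K\subset E^-$.

\begin{lemma}\label{lem_conn}
The set $E^-$ is connected and meets every prime divisor of $E$.
\end{lemma}
\begin{proof}
The planes spanned by $(y,1,0)$ and $(\nu,0,1)$ are totally isotropic. They form a Legendrian family over a component of the unit normal bundle of $C$. Let $\Lambda$ be a smooth projective model of its complexification, such that this family extends to $\Lambda$ and the finitely many Nash functions in (a) are rational on $\Lambda$. Then $\bP_\Lambda\to H$ is generically finite and factors through a finite surjection $\widehat E\to E$. Apply Theorem \ref{thm_conn}.
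\end{proof}

\begin{lemma}\label{lem_open}
The set $K$ is open in $E^-$.
\end{lemma}
\begin{proof}
\emph{Step 1. Points $\iota(y_0,v_0)$ on normal lines.}
Nearby points of $E$ are given by $v=\alpha y+\xi$ and $t=\alpha$. Here $y$ is a complex point near $y_0$, and $\xi$ is a complex normal vector at $y$ tangent to the sphere.

Suppose first that $\xi\neq0$ at the given point. Scale so that $\xi=\nu$ with $\nu\cdot\nu=1$. From $y\cdot y=\nu\cdot\nu=1$ and $y\cdot\nu=0$ we get
\[
h=2\,|\alpha\im y+\im\nu|^2+4\,(\im\alpha)\,(\re y\cdot\im\nu).
\]
Let $x'+ix''$ be complexified analytic coordinates on the unit normal bundle. Since $y\cdot d\nu=0$, the last term is $O(|x''|^3)$. By nondegeneracy $\alpha\,dy+d\nu$ is injective, so the first term is at least a positive multiple of $|x''|^2$. Hence $h\geq0$, with equality only on normal lines.

Suppose now that $\xi=0$ at the given point, and scale so that $\alpha=1$. We have $\bar y\cdot\xi=(\bar y-y)\cdot\xi=O(|\im y|^2|\xi|)$. Therefore
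\[
h=2|\im y|^2+\big(|\xi|^2-|\xi\cdot\xi|\big)+O(|\im y|^2|\xi|).
\]
Again $h\geq0$. Equality forces $y$ to be real and $\xi$ to be a complex multiple of a real vector, so the point is on a normal line.

\emph{Step 2. Real lines near a real zero of $P$.}
The remaining points of $K$ lie over real zeros $\zeta_0=(v_0,t_0)$ of $P$ with $\langle\zeta_0,\zeta_0\rangle>0$. Indeed, if $t_0^2=|v_0|^2$, the only point of $C$ at level $t_0$ is a nondegenerate extremum.

Let $C_0$ be the set of critical points of $\ell_{v_0}$ at level $t_0$. By Lemma \ref{lem_MB}, the initial form of $P$ at $\zeta_0$ is a constant multiple of $\prod(t-\lambda)$, where for general $v$ the product is over the critical values $\lambda$ of $\ell_v|_{C_0}$. Let $\mu$ be its degree. Consider a real direction $\theta=(\vartheta,1)$ with $|\vartheta|\le1$, and the line $\zeta_0+\rho\theta$.
\begin{enumerate}
\item[(i)] If $\vartheta\notin C_0$, then $P$ vanishes to order $\mu$ on this line at $\rho=0$. On every nearby real line, the $\mu$ nearby zeros are real.
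\item[(ii)] If $\vartheta\in C_0$, this is a normal line, and $\partial_tP$ vanishes on it to order exactly $\mu-1$ at $\rho=0$.
\end{enumerate}
In case (i) we have $\ell_\vartheta<1$ on $C_0$, so the initial form does not vanish at $\theta$. Order the $\mu$ real roots $t_i(v)$ near $t_0$ by size. Their gradients at Morse parameters are points of $C$ near $C_0$. So each $t-t_i(v)$ increases at a definite rate along nearby real lines. This gives $\mu$ distinct real zeros on a general nearby line, and the claim follows by continuity. In case (ii), the point $\vartheta$ is the unique maximum of $\ell_\vartheta|_{C_0}$, and it is nondegenerate. So $t=1$ is a simple root of the initial form at $v=\vartheta$.

\emph{Step 3. No zero of $P$ near $\zeta_0$ has timelike imaginary part.}
Otherwise there are non-real zeros, tending to $\zeta_0$, on real timelike lines that tend to a line $\zeta_0+\rho\theta$ as above. By (i), we are in case (ii). Choose a small $\delta$ such that, for $0<|\rho|\le\delta$, we have $\partial_tP(\zeta_0+\rho\theta)\neq0$ and $(\vartheta,v_0+\rho\vartheta)\in\cN$. By Step 1, $h\geq0$ on $\{P=0\}$ near the circle $|\rho|=\delta$ of this line.

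Let $(a,\theta')$ be real and close to $(\zeta_0,\theta)$, with $\theta'$ timelike. Count the non-real zeros of $P(a+\rho\theta')$ in $|\rho|\le\delta$. By \eqref{eq_h}, none lies on the boundary circle. By (i), applied at the real zeros, they cannot tend to the real axis as $(a,\theta')$ varies. So the count is constant on this connected set of lines. For $a=\zeta_0$ and $\theta'=\theta+(0,\epsilon)$, statement (ii) gives
\[
P(a+\rho\theta')=\epsilon\rho^\mu\big(q(\rho)+O(\epsilon)\big),
\]
where $q$ has no zero in the disc. So the count is zero, a contradiction.

\emph{Step 4.} Take a point of $E^-\setminus K_\R$ close to a point of $K_\R$ over $\zeta_0$. It lies in $\cH$, so it corresponds to a local branch of $\{P=0\}$ at some $\zeta$ near $\zeta_0$. Scale $\zeta$ so that $\langle\zeta,\zeta\rangle>0$. By \eqref{eq_h} and Step 3, we have $\zeta=a+i\rho\theta$ with $a,\rho$ real, $\rho\neq0$ and $\theta=(\vartheta,1)$ null.

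The branch contains no non-real point of any nearby real timelike line. By Hurwitz's theorem, it contains the germ of the line $a+\C\theta$. By (i) and (ii) at $a$, this is a normal line, and $\partial_tP$ does not vanish identically on it. So only one branch at $\zeta$ contains the line, namely the one given by $\iota$. The point therefore belongs to $K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_trace}]
Lemmas \ref{lem_conn} and \ref{lem_open} give $E^-=K$. In particular $h=0$ on $E^-$. Since $h(0,1)<0$, the point $[0:1]$ is not on $H$, and so $E\to\bP^n$ is finite. By \eqref{eq_h}, every point of $E$ over $\R\bP^n$ is in $E^-$, and hence in $K_\R$. Thus $E\to\bP^n$ has degree $b$, and $T$ is the trace of the rational section $\varphi$ of $\mathcal O_E(e)$. In particular $T$ is rational.

Each polar component of $T$ is the image of a polar prime divisor $D$ of $\varphi$. By Lemma \ref{lem_conn}, $D$ meets $K$. Since $\varphi$ is holomorphic near $K\setminus K_\R$, the divisor $D$ meets $K_\R$. So the polar component contains a real point, contrary to (c). Hence $T$ has no poles.
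\end{proof}

\subsection{The local theorem}
Theorem \ref{thm_hyp} will follow from a local statement about all eikonal families.

\begin{theorem}\label{thm_local}
For every eikonal family $G$, the polynomial $P_G$ is analytic at every parameter.
\end{theorem}
\begin{proof}
We use induction on $\dim C$, the case of a point being trivial. If $G_{s_0}$ is not constant, its critical components have smaller dimension, and reduction gives the result. So we may assume $s_0=0$ and $G_0=0$.

Identify $C$ with its image under $\nabla_wG(\cdot,0)$. The affine span of $C$ cuts the unit sphere in a sphere of some dimension $n$, which we identify with $S^n$ by a similarity. After a linear change of parameters we have $s=(v,\eta)$, where $v\in\R^{n+1}$ corresponds to the components of $w$ parallel to the span, and
\[
G(y,v,0)=\ell_v(y)+O(|v|^2).
\]

\emph{Case 1: $C\neq S^n$.}
The rescaled family $\widetilde G(y,v,\eta,\tau)$ equals $\ell_v(y)$ at $\eta=0$, $\tau=0$. This function is not constant on $C$ for real $v\neq0$. By reduction and induction, $P_{\widetilde G}$ is analytic at all such points $(v,0,0)$. In particular, $C$ satisfies the assumptions of the previous subsection, with $P=P_{\widetilde G}|_{\eta=0,\tau=0}$.

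For $(y,v)\in\cN$, let $\lambda(y,v;\eta,\tau)$ be the critical value of $\widetilde G$ that continues $\ell_v(y)$. Fix $k\geq1$, and let $\varphi_{\alpha,j}$ be the Taylor coefficient of $\eta^\alpha\tau^j$ in $\lambda^k$. It is holomorphic on $\cN$ and homogeneous of degree $k+j-|\alpha|$. We check the hypotheses of Proposition \ref{prop_trace}.

The Taylor coefficients of $\widetilde G$ in $(\eta,\tau)$ are polynomials in $v$ with Nash coefficients. So (a) follows by solving the critical equations order by order. Implicit differentiation of $P_{\widetilde G}(v,\eta,\tau,\lambda)=0$ expresses $\varphi_{\alpha,j}$ as an analytic function of $(v,t)$ divided by a power of $\partial_tP$. This is (b). Finally, the trace $T_{\alpha,j}$ is a Taylor coefficient of the $k$-th power sum of the roots of $P_{\widetilde G}$, which gives (c). Hence $T_{\alpha,j}$ is a homogeneous polynomial of degree $k+j-|\alpha|$.

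Let $p_k(s)$ be the $k$-th power sum of the critical values of $G_s$. Near a point $(v_0,0,0)$ with $\ell_{v_0}$ Morse, we have a convergent expansion
\[
\tau^{-k}p_k(\tau v,\tau\eta)=\sum_{j\geq0}\tau^j\,p_{k,j}(v,\eta),\qquad p_{k,j}=\sum_\alpha\eta^\alpha T_{\alpha,j}(v).
\]
Here $p_{k,j}$ is a homogeneous polynomial of degree $k+j$. Cauchy's estimates bound it by $A^{j+1}$ on a fixed complex ball around $(v_0,0)$, for some $A$. By Bernstein's inequality, a bound of the same form holds on the unit ball. So $\sum_jp_{k,j}$ converges near the origin. Its sum agrees with $p_k$ on an open set accumulating at $0$. The Morse parameters in a small ball form a connected set on which $p_k$ is analytic, so the two functions agree on this set. Thus all power sums, and hence $P_G$, are analytic at $0$.

\emph{Case 2: $C=S^n$.}
Members with $|\eta|\ll|v|\ll1$ have two critical points, so $b=2$. A member that is neither Morse nor constant would have a critical manifold of positive dimension and a second critical component. Nearby Morse members would then have at least three critical points. So every member is Morse or constant.

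Fix a small $\delta$ and let $|\eta|\ll\delta$. The members with $|v|\le\delta$ cannot all be Morse. Otherwise their maximum points would extend a degree one map $\{|v|=\delta\}\to S^n$ over the ball. So one of them is constant. Its parameter is the unique small solution $v$ of $\int_{S^n}G(y,v,\eta)\,y\,dy=0$, and this solution is analytic in $\eta$.

Return to the parameters $(w,\sigma)$. We have shown that
\[
F_\sigma=\{(w,t)\;:\;G(\cdot,w,\sigma)\equiv t\}
\]
is a submanifold of codimension $n+2$ in the Minkowski space $\R^m\times\R$, depending analytically on $\sigma$. Differentiating along $F_\sigma$ shows that each vector $(\nabla_wG(y,w,\sigma),1)$ is a null normal of $F_\sigma$. So the normal spaces are Lorentzian. Their null directions form an $n$-sphere in which $C=S^n$ is embedded, so every null normal direction arises in this way.

For fixed $\sigma$, the triples $(w,G,\nabla_wG)$ at critical points form an immersed Legendrian submanifold of the space of $1$-jets $(w,t,p)$. It lies in $\{|p|=1\}$. It is therefore tangent to the characteristics $(w+\rho p,\,t+\rho,\,p)$ of this hypersurface. Hence, at every point $(w,t)$ near the origin on a null normal line of $F_\sigma$, the number $t$ is a critical value of $G(\cdot,w,\sigma)$.

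The union of these lines is $\{\Omega=0\}$, where $\Omega(w,t,\sigma)$ is the Lorentz square of the normal vector from $F_\sigma$ to $(w,t)$. This function is analytic, and it vanishes to order two on the $t$-axis. The $t$-direction is timelike, so the Weierstrass polynomial of $\Omega$ has two real roots. They are distinct for $w$ outside the projection of $F_\sigma$. So this polynomial is $P_G$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm_hyp}]
By Proposition \ref{prop_alg}, the height functions on $M$ form an eikonal family. They are Morse--Bott by Lemma \ref{lem_MB}. Hence $M\subset\R^{N+1}$ is taut by Theorem \ref{thm_OW}, and $b=\beta(M)$. The coefficients of $P_G$ are homogeneous, and they are analytic at $w=0$ by Theorem \ref{thm_local}. So $P=P_G$ is a homogeneous polynomial of degree $b$. By continuity and the Morse--Bott property, its roots are the critical values for every real $w$.

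The $b$ real sheets $t=\ell_w(y)$ are generically distinct. They are Zariski dense in the dual variety of the Zariski closure of $M$, which is irreducible. So the dual variety is a hypersurface of degree at least $b$ contained in $\{P=0\}$. Hence $P$ is its equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Assume (1). Then $M$ is algebraic. Its stereographic image $M'\subset S^N$ is Dupin, and Lemma \ref{lem_MB} for $M'$ gives (3).

To prove (5), consider the ED correspondence
\[
\mathcal E=\{(x,u)\;:\;x\in X_\reg,\ u-x\perp T_xX\}.
\]
It is irreducible, and its degree over $\C^N$ is $\EDdeg(X)$. Send $(x,u)$ to the sphere with center $u$ through $x$. Under stereographic projection, this sphere is a hyperplane section tangent to the Zariski closure of $M'$. By Theorem \ref{thm_hyp} and biduality \cite[Chapter 1]{GKZ}, we obtain a birational map from $\mathcal E$ to the hypersurface $\{P=0\}\subset\bP^{N+1}$. Passing from a sphere to its center is a linear projection of $\bP^{N+1}$ from a point. Therefore $\EDdeg(X)\le\deg P=\beta(M)$, and \eqref{eq_ineq} gives (5).

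By \eqref{eq_ineq}, condition (5) implies (6). It also implies (4), because the number of critical points is locally constant off the focal set. Theorem \ref{thm_OW} gives $(4)\Rightarrow(3)$. A fold is not Morse--Bott, so $(3)\Rightarrow(1)$.

If (1) fails, some $d_u|_M$ has a fold. By Subsection \ref{ss_fold}, the focal set then contains a hypersurface, so (2) fails. If $M$ is algebraic, then for an open set of real $u$ the complexification of $M$ has non-real critical points. For general such $u$ they lie in $X_\reg$, so (6) fails.

Finally, assume (1), and hence (3). The degenerate critical pairs $(x,u)$ form a semialgebraic set of dimension at most $N-1$. It maps onto the focal set with fibers of positive dimension. So the focal set has dimension at most $N-2$, which proves (2).
\end{proof}

\section{Applications and examples}\label{sec5}

\subsection{Non-generic data}

\begin{proof}[Proof of Corollary \ref{cor_limit}]
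Up to a constant, $d_u-tg$ is a distance function $d_{u'}$. For general $g$ and all small real $t\neq0$, the point $u'$ is general. By Theorem \ref{thm_main}(6), the critical points on $X_\reg$ are then exactly those on $M$. The function $d_u|_M$ is Morse--Bott and each $g|_{C_j}$ is Morse. So these points converge bijectively to the critical points of the functions $g|_{C_j}$. The family is algebraic in $t$, so the limit along the real axis is the limit in \eqref{eq_MRW}. Each $C_j$ is taut by Theorem \ref{thm_OW}, and hence $g|_{C_j}$ has $\beta(C_j)$ critical points.
\end{proof}

\begin{ex}[Torus of revolution]
A ring torus in $\R^3$ is Dupin, so its ED degree is $4$. For $u$ on the axis of revolution, the critical locus consists of two circles, and Corollary \ref{cor_limit} reads $4=2+2$. For $u$ on the core circle, it consists of a meridian and two points, and the corollary reads $4=2+1+1$. Every compact smooth M\"obius image of the torus also has ED degree $4$.
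\end{ex}

\subsection{Euclidean distance degrees}

\begin{ex}[Matrix manifolds]
Orbits of isotropy representations of symmetric spaces are taut \cite{Ce}. Theorem \ref{thm_main} gives the ED degree $2^{n-1}$ for $SO(n)\subset\R^{n\times n}$. It gives $n!/(n_1!\cdots n_r!)$ for the real symmetric $n\times n$ matrices with fixed eigenvalues of multiplicities $n_1,\dots,n_r$. These values agree with those obtained from normal forms in \cite{BD,BiD}.
\end{ex}

\begin{ex}[Inhomogeneous hypersurfaces]
Let $M$ be a compact connected Dupin hypersurface of a sphere with $k$ principal curvatures of constant multiplicities. Then $\beta(M)=2k$ by \cite{Th}. So $M$ and its compact stereographic images have ED degree $2k$, and all their critical points for general real data are real. This covers every isoparametric hypersurface, including the inhomogeneous ones of Ferus, Karcher and M\"unzner. It also covers the examples of Pinkall--Thorbergsson and Miyaoka--Ozawa, which are not Lie equivalent to isoparametric hypersurfaces; see \cite{CR} for these constructions.
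\end{ex}

\subsection{Convex algebraic geometry}
Let $M\subset S^N$ be taut. By Theorem \ref{thm_hyp}, the maximum of $\ell_w$ on $M$ is the largest root of $P(w,\cdot)$. Hence the cone
\[
\{(w,t)\;:\;\ell_w\le t\text{ on }M\}
\]
is the hyperbolicity cone of an irreducible polynomial of degree $\beta(M)$. In other words, the cone over the convex hull of any taut submanifold of a sphere is dual to a hyperbolicity cone. For the Veronese embedding of $\R\bP^{n-1}$, these are the cone of positive semidefinite matrices and the determinant.

\begin{remark}
The Eckart--Young theorem shows that singular varieties can also have only real critical points. Our proof uses smoothness and compactness in the reduction to critical submanifolds. We do not know whether the Dupin condition on the smooth real points of an arbitrary irreducible real variety, assumed Zariski dense, forces all critical points to be real.
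\end{remark}

\end{document}
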